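\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,bm}
\usepackage[margin=2.4cm]{geometry}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\rh}{\mathrm{h}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rc}{\mathrm{c}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Grad}{grad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
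\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks

\begin{document}

\title{Quantisation of the dipole moment of waveless three-dimensional gravity flows on water of finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A steady gravity flow is \emph{waveless} if it differs from a uniform stream by a disturbance of finite energy. This paper treats smooth waveless solutions of the nonlinear three-dimensional water-wave problem in finite depth outside a bounded region, inside which nothing is assumed. Their dipole moment is quantised: at Froude number $F<1$ it is parallel to the stream and equals $-\frac{8\pi}{3}n(n+1)\sqrt{1-F^2}$ for some integer $n$. It follows that no ship in potential flow which clears the bed is waveless, whatever its shape and speed, and that no solitary gravity wave with localised vorticity has nonnegative impulse. The flow is continued analytically towards the complex characteristics of the long-wave equation. There it reduces to a solution of the Korteweg--de Vries equation in imaginary time, whose initial value must be reflectionless.
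\end{abstract}

\section{Introduction}

\subsection{The hydrodynamic problem}

A disturbance travels with constant speed $c>0$ through a layer of inviscid, incompressible fluid. The layer rests on a horizontal bed, has a free upper surface, and is subject to gravity but not to surface tension. We take the density, the speed $c$ and the undisturbed depth $h$ as units and move with the disturbance. The flow is then steady, with velocity $\bm u=\bm e_1+\bm v$, and the only parameter is the Froude number $F=c/\sqrt{gh}$. Write $\bm x=(x,y)$ and $\nabla=(\partial_x,\partial_y)$, and let the subscript $\rh$ denote the horizontal part of a vector. Outside some vertical cylinder the fluid occupies
$$D_\eta^R=\{(\bm x,z)\colon|\bm x|>R,\ -1<z<\eta(\bm x)\}$$
and satisfies
\begin{alignat}{2}
\curl\bm v=\bm 0,\quad\Div\bm v&=0\qquad&&\mbox{in $D_\eta^R$,}\label{E1}\\
v_3&=0&&\mbox{at $z=-1$,}\label{E2}\\
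\bm u\cdot\bm n&=0&&\mbox{at $z=\eta$,}\label{E3}\\
v_1+\tfrac12|\bm v|^2+F^{-2}\eta&=0&&\mbox{at $z=\eta$,}\label{E4}
\end{alignat}
where $\bm n=(-\eta_x,-\eta_y,1)$. We call a solution of \eqref{E1}--\eqref{E4} a \emph{waveless flow} if $\inf\eta>-1$ and $\eta$, $\bm v$ and all their derivatives are square integrable. A Kelvin wake, which contains a fixed amount of energy per unit length, is thereby excluded. No smallness, symmetry or rate of decay is assumed.

Two classical questions concern such flows. The first is whether fully localised solitary waves exist without surface tension. With surface tension they were found by Groves \& Sun \cite{GS} and Buffoni, Groves \& Wahl\'en \cite{BGW} for irrotational flows, and by Groves \& Wahl\'en \cite{GW} for Beltrami flows. Without it, Craig \cite{Craig} excluded irrotational waves of one sign, and Lokharu \& Nilsson \cite{LN} have recently excluded all irrotational waves of finite energy. Their proof, like that of de Bouard \& Saut \cite{dBS} for the KP-II equation, rests on an integral identity over the whole fluid. Vorticity or a solid boundary adds a term of indefinite sign to this identity.

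The second question is whether a ship can be shaped so that it makes no waves. Krein showed that in Michell's linear thin-ship theory no hull of finite size does so (see Kostyukov \cite{Kost}). Waveless disturbances do occur in two dimensions (see Tuck \cite{Tuck}). The nonlinear question has been studied by exponential asymptotics for slow two-dimensional ships (Trinh, Chapman \& Vanden-Broeck \cite{TCV}), and Keeler, Binder \& Blyth \cite{KBB} remove the three-dimensional wake in a model equation by tailoring the forcing. Here both questions are approached through one theorem about the exact exterior problem \eqref{E1}--\eqref{E4}.

\subsection{Heuristics}

The velocity at the bed and the excess volume flux,
$$\bm b=\bm v_\rh|_{z=-1},\qquad\bm q=\eta\bm e_1+\int_{-1}^\eta\bm v_\rh\dd z,$$
are respectively curl-free and divergence-free planar fields. The circulation of $\bm b$ and the flux of $\bm q$ for a large circle are independent of its radius, and vanish because both fields are square integrable. The fields therefore have smooth curl-free and divergence-free extensions to $\R^2$. In linear long-wave theory $\bm q=\Lambda\bm b$ with $\Lambda=\operatorname{diag}(1-F^2,1)$. The total defect in this relation,
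\begin{equation}
\bm p=\lim_{\ell\to\infty}\int_{\R^2}\gamma_\ell\,(\Lambda\bm b-\bm q)\dd\bm x,\qquad\gamma_\ell=\ee^{-|\bm x|^2/\ell^2},\label{defp}
\end{equation}
is the \emph{dipole moment} of the flow. The limit exists (Proposition \ref{dipole}). It is the same for all such extensions in $L^2(\R^2)$, since a compactly supported curl-free or divergence-free field has zero integral. For $F<1$ we write $\delta=\sqrt{1-F^2}$; the far field of $\bm b$ is then
\begin{equation}
\bm b^\infty=\frac1{4\pi\delta}\nabla(\bm p\cdot\nabla)\log(x^2+\delta^2y^2).\label{far}
\end{equation}

Steady linear waves satisfy $F^2k_1^2=|\bm k|\tanh|\bm k|$. In linear theory a compactly supported source makes no waves only if its Fourier transform vanishes on this curve. By analytic continuation it then vanishes on the complex branches through the origin, so that $\bm p=\bm0$. This reasoning fails for the nonlinear problem. The field \eqref{far} has double poles on the complex lines $x=\pm\ii\delta y$, and near a double pole the nonlinear terms are exactly as large as the dispersive terms.

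The model equation shows that the failure is real. The lumps of the KP-I equation have the form $-2\partial_x^2\log\tau$, where $\tau$ is a polynomial of degree $n(n+1)$ (Liu, Wei \& Yang \cite{LWY}); the waves in \cite{GW} are built from those with $n=1,2$. The substitution $(x,y)\mapsto(\ii x,\ii y)$ turns symmetric lumps into real solutions of the KP-II equation
$$\partial_x^2(u_{xx}+u+3u^2)+u_{yy}=0,$$
which models gravity waves with $F$ slightly less than one. The first is $2\partial_x^2\log(x^2+y^2-3)$. It is regular outside a disc and has a nonzero dipole moment, but no wake. Our main result is that the numbers $n(n+1)$ govern the full Euler equations, at every Froude number below one and every amplitude.

\begin{theorem}\label{main}
Let $\bm p=(p_1,p_2)$ be the dipole moment of a waveless flow.
\begin{itemize}
\item[(i)] If $F\geq1$ then $p_1=0$.
\item[(ii)] If $F<1$ then $p_2=0$ and
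$$p_1=-\frac{8\pi}{3}\,n(n+1)\sqrt{1-F^2}\qquad\mbox{for some $n\in\{0,1,2,\ldots\}$.}$$
\end{itemize}
\end{theorem}

In particular $p_1\leq0$, whereas the natural sources of a flow have $p_1>0$. The identities which show this are finite-depth counterparts of those of Wheeler \cite{Wheeler} and Chen, Walsh \& Wheeler \cite{CWW}.

A \emph{solitary wave with localised vorticity} is a nontrivial solution, smooth up to the boundary, of
$$(\bm u\cdot\Grad)\bm u+\Grad(P+F^{-2}z)=\bm0,\qquad\Div\bm u=0$$
in $\{-1<z<\eta\}$, where $\eta\colon\R^2\to(-1,\infty)$, with \eqref{E2}, \eqref{E3} and $P=0$ at $z=\eta$. We require that $\eta$, $\bm v$ and their derivatives are square integrable, and that the support of $\curl\bm u$ is bounded and does not meet the bed. Its \emph{impulse} in the direction $-\bm e_1$ in which it travels through the water is
$$I=\iiint z\,(\curl\bm u)_2\dd z\dd\bm x-\iint\eta\,(v_1+\eta_xv_3)|_{z=\eta}\dd\bm x,$$
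the sum of the usual impulses of the vortex and the surface.

\begin{theorem}\label{vortex}
There is no solitary wave with localised vorticity and $I\geq0$, for any $F>0$. More precisely, every solitary wave with localised vorticity has $\bm b\neq\bm0$, and $I+\frac12F^2\|\bm b\|_{L^2}^2$ equals one of the values of $p_1$ in Theorem \ref{main}.
\end{theorem}

A \emph{waveless ship} consists of a Lipschitz domain $\Omega\subseteq\{z>-1\}$ of bounded height which contains a layer $\{-1<z<-1+\epsilon\}$, and a harmonic function $\phi$ on $\Omega$. We require that $\bm v=\Grad\phi$ is continuous on $\overline\Omega$, that $\bm u$ is tangent to $\partial\Omega$, and that the restriction to $\{|\bm x|>R\}$ is a waveless flow for some $R$. The weight supported by the water is
$$\WW=\int_{\partial\Omega\setminus\{z=-1\}}P\,\hat n_3\dd S,\qquad P=-F^{-2}z-v_1-\tfrac12|\bm v|^2,$$
where $\hat{\bm n}$ is the outward unit normal. This definition admits floating and submerged bodies of any shape and number, and compactly supported surface pressures.

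\begin{theorem}\label{ship}
There is no waveless ship with $\WW\geq0$, for any $F>0$, apart from the uniform stream in $\Omega=\{-1<z<0\}$.
\end{theorem}

\begin{remark}
We do not know whether the values $n\geq1$ are attained, and solitary waves with negative impulse are constrained but not excluded. For irrotational solitary waves the theorem in \cite{LN} needs less regularity than ours, and it also covers infinite depth.
\end{remark}

\subsection{Reformulation}

Put $\sigma=(1+z)\eta$ and $\bm V(\bm x,z)=\bm v(\bm x,z+\sigma)$ for $-1<z<0$. The derivative $\partial_j$ becomes $\partial_j^\sigma=\partial_j-(1+\eta)^{-1}(\partial_j\sigma)\partial_z$. We embed \eqref{E1} in the determined (Moisil--Teodorescu) system
$$\Div^\sigma\bm V=0,\qquad\curl^\sigma\bm V=\Grad^\sigma\varrho,$$
with $\varrho=0$ at $z=-1$ and $z=0$; the given flow has $\varrho\equiv0$. For $W=(\bm V,\varrho)$ this system reads $\DD^\sigma W=0$, where
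$$\DD=\partial_x-A\partial_y-B\partial_z,\quad AW=(-W_2,W_1,-W_4,W_3),\quad BW=(-W_3,W_4,W_1,-W_2).$$
Our unknown is $U=(w,\eta)$ with $w=W+(\frac12\bm V\cdot\bm V,0,0,0)$. It obeys the \emph{linear} boundary conditions
\begin{equation}
w_3=w_4=0\ \mbox{ at $z=-1$},\qquad w_4=0,\ \ \eta=-F^2w_1\ \mbox{ at $z=0$.}\label{BC}
\end{equation}
Where $U$ and $\nabla\eta$ are small, $\DD^\sigma W=0$ is equivalent to $W_z=(1+\eta)(B+\sigma_x-\sigma_yA)^{-1}(W_x-AW_y)$, and hence to an equation
\begin{equation}
w_z=\mathsf a(z,U,\nabla\eta)\nabla w\label{wz}
\end{equation}
with analytic $\mathsf a$. Condition \eqref{E3} is $\eta_x-w_3=-\bm V_\rh\cdot\nabla\eta$ at $z=0$. Together these equations take the form
\begin{equation}
\LL U=\NN(U),\qquad\LL U=(\DD w,\ \eta_x-w_3|_{z=0}),\qquad\NN(U)=\mathsf n(U,\nabla\eta)\nabla U.\label{eq}
\end{equation}
We regard $U$ as a function of $\bm x$ with values in $E_2=L^2(-1,0)^4\times\C$ or $E_\infty=C[-1,0]^4\times\C$. The map $\mathsf n\colon E_\infty\times\C^2\to L(E_\infty^2,E_\infty)$ is analytic near the origin and vanishes there.

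After multiplication by a cut-off function of $\bm x$, the given $U$ is defined on $\R^2$, satisfies \eqref{BC} everywhere and solves \eqref{eq} for large $|\bm x|$. Set
$$\FF=\LL U,\qquad\HH=\Big(\FF,\ \ w_\rh|_{z=-1}-\bm b,\ \ \eta\bm e_1+\int_{-1}^0w_\rh\dd z-\bm q\Big).$$
For large $|\bm x|$ the function $\HH$ is at least quadratic in $(U,\nabla U)$, so $\HH$ is integrable over $\R^2$.

\subsection{Reduction}

Most of the work lies in the following result, which says that a waveless flow continues analytically almost as far as the poles of \eqref{far}.

\begin{theorem}\label{anal}
Suppose that $F<1$. There are a constant $C_0$ and a holomorphic $E_\infty$-valued continuation of $U$ with the following property. If $x\in\C$ and $y\geq0$ satisfy
\begin{equation}
|\Im x|\leq\delta y,\qquad d:=\delta y-|\Im x|+|\Re x|\geq C_0(1+y)^{1/3},\label{region}
\end{equation}
then the continuation is defined and $O(d^{-2})$ on the ball in $\C^2$ with centre $(x,y)$ and radius $d/C_0$.
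\end{theorem}

To prove it we treat \eqref{eq} as an evolution equation in a horizontal direction, in the manner of Kirchg\"assner \cite{Kirch}. We use the slightly tilted coordinates
$$t=x+ay,\qquad s=y,$$
where $a\in(0,\frac12\delta)$ is fixed in Lemma \ref{zeros}. The dual variables $(\zeta,m)$ are given by $\bm k=(\zeta,m+a\zeta)$, and $m$ is always real. In Section \ref{linear} we find the rate at which $U$ decays. In Section \ref{analyticity} we construct a holomorphic solution over a half-plane $\{t>T\}$ and show that it coincides with $U$. The same is done upstream, and because of the tilt the two half-planes overlap. In Section \ref{derivation} we magnify the edge of the region \eqref{region} and obtain the KdV equation in imaginary time. This equation is ill posed, and in Section \ref{solution} we show that it is solvable only for the stated values of $\bm p$. Seeking radiation near a complex singularity is an idea familiar from asymptotics beyond all orders (Segur \& Kruskal \cite{SK}); here the reciprocal of the distance from the source replaces a small parameter.

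\subsection{Function spaces}

We write $\hat f(\bm k)=\int f\ee^{-\ii\bm k\cdot\bm x}\dd\bm x$, and $\hat f(t,m)$ for the transform in $s$ alone. Implicit constants may depend upon $F$ and the flow, but not upon the parameters $T\geq1$, $\varepsilon\in(0,\frac12]$ and $\ell$. Define the convex cones
$$\KK(M,\kappa)=\{(\zeta,m)\in\C\times\R\colon\Im\zeta\geq\max(M|\Re\zeta|,\kappa|m|)\},$$
and put
$$M_\star=\delta/a>2,\qquad\KK_\varepsilon=\KK(M_\star-\varepsilon,\tfrac12).$$
On these cones $|\bm k|$ is comparable to $\Im\zeta$. Let $\nu$ be a vector-valued measure on $\KK_\varepsilon\setminus\{0\}$. For $\rho\in2^{\mathbb Z}$, restrict $|\nu|$ to the shell $\{\rho\leq\Im\zeta<2\rho\}$ and project it onto the $m$-axis. We require the result to have a density $g_\rho\in L^2(\R)$, and set $[\nu]_\rho=\rho^{1/2}\|g_\rho\|_{L^2}$. Since $|m|\leq4\rho$ on the shell, its mass is $O([\nu]_\rho)$. With $N=9$ and
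$$\varpi(\rho)=(T\rho)^{-1}+1+\rho^N,$$
let $X$, $Y$ and $Z$ be the Banach spaces of functions
$$f(t,s)=\int\ee^{\ii(\zeta t+ms)}\dd\nu(\zeta,m),\qquad t\geq0,\ s\in\R,$$
whose norms are the infima over all such representations of respectively
$$\sum_\rho\varpi(\rho)[\nu]_\rho,\qquad\sum_\rho\rho^{-1}\varpi(\rho)[\nu]_\rho,\qquad\sum_\rho(1+\rho^{N-1})[\nu]_\rho.$$
Values are in $E_\infty$ unless the context indicates otherwise. The condition $\Im\zeta\geq\frac12|m|$ acts like the exponential weights of Foias \& Temam \cite{FT}. It makes $\partial_x$ elliptic, and thereby removes the loss of derivatives in the pure gravity problem.

\begin{proposition}\label{spaces}$ $
\begin{itemize}
\item[(i)] Each $f\in X$ extends holomorphically to the set $\{(M_\star-\varepsilon)^{-1}|\Im t|+2|\Im s|<\Re t\}$, where $|f|\lesssim\|f\|_X$. On the real half-plane its derivatives of order at most $N$ are square integrable and $O(T\langle t\rangle^{-1}\|f\|_X)$.
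\item[(ii)] The estimate $\|\NN(f)-\NN(g)\|_Y\lesssim(\|f\|_X+\|g\|_X)\|f-g\|_X$ holds in a ball about the origin of $X$ whose radius is independent of $T$ and $\varepsilon$.
\end{itemize}
\end{proposition}
\pf (i) On the given set $\Im(\zeta t+ms)$ is at least a positive multiple of $\Im\zeta$, locally uniformly. On the real half-plane a shell contributes $O(\rho^j\ee^{-\rho t}[\nu]_\rho)$ to a derivative of order $j$, and $O(\rho^{j-1}[\nu]_\rho)$ to its $L^2$-norm (with values in $E_2$). It remains to note that $\rho^j+\rho^{j-1}\lesssim T\varpi(\rho)$ for $0\leq j\leq N$.

(ii) Multiplication of functions corresponds to convolution of measures, which preserves $\KK_\varepsilon$. The convolution of pieces in shells $\rho\leq\rho'$ lies in the shells $\rho'$ and $2\rho'$, and has size $O([\nu]_\rho[\nu']_{\rho'})$ by Young's inequality. Since $\rho^{-1}\varpi(\rho)$ is at least one and is the sum of $\rho^{N-1}$ and a decreasing function, we obtain $\|fg\|_Z\lesssim\|f\|_Z\|g\|_Z$ and $\|fg\|_Y\lesssim\|f\|_Z\|g\|_Y$. Moreover $\|f\|_Z+\|\nabla f\|_Z+\|\nabla f\|_Y\lesssim\|f\|_X$. The result follows by expanding $\mathsf n$ in its power series.\qed

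\section{The linear problem and decay}\label{linear}

\subsection{The dipole moment}

Let $\LL(\bm k)$ be the operator obtained from $\LL$ by replacing $\nabla$ with $\ii\bm k$, subject to \eqref{BC}. Put
$$\mu=k_1^2+k_2^2,\qquad\mathtt c=\cosh\sqrt\mu,\qquad\mathtt s=\frac{\sinh\sqrt\mu}{\sqrt\mu},\qquad\Delta_0=\mu\mathtt s-F^2k_1^2\mathtt c.$$
The equation $\DD(\bm k)w=0$ is $w'=\mathsf Cw$, where $\mathsf C=B^{-1}(\ii k_1-\ii k_2A)$ satisfies $\mathsf C^2=\mu$. Its solution with $w(-1)=(\beta_1,\beta_2,0,0)$ is
\begin{equation}
w_\rh=\bm\beta\cosh\sqrt\mu(z+1),\qquad(w_3,w_4)=\ii(-\bm k\cdot\bm\beta,\ k_1\beta_2-k_2\beta_1)\frac{\sinh\sqrt\mu(z+1)}{\sqrt\mu}.\label{shoot}
\end{equation}

\begin{proposition}\label{dipole}
For every $F>0$ the limit \eqref{defp} exists, and there are entire operator-valued functions $\mathsf E_j(\bm k)$ such that
\begin{equation}
\hat U=\mathsf E_0\hat{\bm b}+\mathsf E_1\hat\HH,\qquad\Delta_0\hat{\bm b}=\bm k\,(\bm k\cdot\mathsf E_2\hat\HH),\qquad\bm p=\mathsf E_2(\bm0)\hat\HH(\bm0).\label{low}
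\end{equation}
\end{proposition}
\pf Integrating $\LL(\bm k)\hat U=\hat\FF$ upwards from the bed and using \eqref{BC}, \eqref{shoot}, we obtain the first formula and
$$\hat{\bm q}=\mathtt s\,\hat{\bm b}-F^2\mathtt c\,\hat b_1\bm e_1-\mathsf E_2\hat\HH.$$
The second formula follows because $\bm k\cdot\hat{\bm q}=0$ and $\hat{\bm b}$ is parallel to $\bm k$. Near the origin $\Lambda\hat{\bm b}-\hat{\bm q}=\mathsf E_2\hat\HH+O(|\bm k|^2)\hat{\bm b}$, and $\hat\HH$ is continuous. Since $(2\pi)^{-2}\hat\gamma_\ell$ is an approximate identity with $\||\bm k|^2\hat\gamma_\ell\|_{L^2}\to0$, Parseval's theorem gives the third.\qed

\noindent{\bf Proof of Theorem \ref{main}(i).} The function $1/\Delta_0$ is not square integrable near any real zero of $\Delta_0$, while $\hat{\bm b}\in L^2$. The continuous function $\bm k\cdot\mathsf E_2\hat\HH$ therefore vanishes at all these zeros. For $F\geq1$ there are zeros tending to the origin with $\bm k/|\bm k|\to F^{-1}(1,\pm\sqrt{F^2-1})$. Hence $p_1\pm\sqrt{F^2-1}\,p_2=0$.\qed

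From here to the end of Section \ref{solution} we suppose that $F<1$. In this case $\Delta_0=\delta^2k_1^2+k_2^2+O(|\bm k|^4)$, and \eqref{low} shows by dominated convergence that
\begin{equation}
\ell^2\bm b(\ell\,\cdot)\to\bm b^\infty\quad\mbox{in the sense of distributions as $\ell\to\infty$.}\label{blowdown}
\end{equation}

\subsection{The boundary-value problem}

Applied to \eqref{shoot}, the two conditions which remain at $z=0$ are $(k_1\beta_2-k_2\beta_1)\mathtt s=0$ and $(\bm k\cdot\bm\beta)\mathtt s-F^2k_1\beta_1\mathtt c=0$. The matrix of this system vanishes at $\bm k=\bm0$, and up to sign its determinant is $\Delta=\mathtt s\Delta_0$. By Cramer's rule
\begin{equation}
\MM(\bm k):=\LL(\bm k)^{-1}=\Delta(\bm k)^{-1}\mathsf B(\bm k),\qquad\mbox{where $\mathsf B$ is entire and $\mathsf B(\bm0)=0$.}\label{cramer}
\end{equation}
The next lemma is proved in Appendix \ref{disprel}. Its point is that the long waves are the least damped, relative to their frequency.

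\begin{lemma}\label{zeros}
For sufficiently small $a>0$ the zeros $(\zeta,m)\neq(0,0)$ of $\Delta$ have the following properties.
\begin{itemize}
\item[(i)] For each $m$ there are two real zeros $\omega_\pm(m)$. They are simple, and $\pm\omega_\pm$ is comparable to $\langle m\rangle^{1/2}$.
\item[(ii)] The other zeros occur in conjugate pairs, and those with $\Im\zeta>0$ lie in $\KK(M_\star,\frac34)$. There are $m_0>0$ and $M^\star\in(M_\star,1/a)$ such that they all lie in $\KK(M^\star,\frac34)$, except for one simple zero $\zeta_0(m)=O(|m|)$ for each $m$ with $0<|m|<m_0$.
\end{itemize}
\end{lemma}

Fix $M_\star<M_1<M_2<M^\star$. For each $m$ let $\Gamma_0$, $\Gamma_1$ and $\Gamma_2$ be the contours in the $\zeta$-plane which bound $\KK(1,\frac14)$, $\KK(M_1,\frac12)$ and $\KK(M_2,\frac23)$, oriented from left to right. Denote the residues of $\MM$ at $\omega_\pm$ and $\zeta_0$ by $R_\pm(m)$ and $R_0(m)$, with $R_0=0$ for $|m|\geq m_0$, and write
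$$\MM=\MM_\re+\sum_\pm\frac{R_\pm}{\zeta-\omega_\pm}=\MM_1+\frac{R_0}{\zeta-\zeta_0}.$$

\begin{lemma}\label{resolvent}
The following estimates hold in $L(E_p,E_p)$ for $p=2$ and $p=\infty$.
\begin{itemize}
\item[(i)] $\|R_\pm\|\lesssim\langle m\rangle^{1/2}$ and $\|R_++R_-\|+\|R_0\|\lesssim1$.
\item[(ii)] $\|\MM_\re\|\lesssim|\bm k|^{-1}$ on and between $\Gamma_0$ and its complex conjugate.
\item[(iii)] $\|\MM_1\|\lesssim|\bm k|^{-1}$ on and between $\Gamma_0$ and $\Gamma_2$.
\end{itemize}
\end{lemma}
\pf Near the origin $\Delta$ is a nonvanishing multiple of $(\zeta-\zeta_0)(\zeta-\bar\zeta_0)$, and $\mathsf B=O(|\bm k|)$. For bounded $\bm k$ all assertions therefore follow from \eqref{cramer} and Lemma \ref{zeros}.

Now let $|\bm k|$ be large and $|\zeta|\geq\frac12|m|$, with $\zeta$ on or between $\Gamma_2$ and its conjugate. The points at which $\mu\in(-\infty,0]$ lie in $\KK(1/a,\frac34)$ or its conjugate, so $\Re\sqrt\mu\gtrsim|\bm k|$ by homogeneity. The equation $w'=\mathsf Cw$ thus has an exponential dichotomy with bounded projections and rate comparable to $|\bm k|$. Given $f\in E_p$ of unit norm, convolution yields a solution of the differential equation in $\LL(\bm k)U=f$ with norm $O(|\bm k|^{-1})$ and boundary values $O(|\bm k|^{-1+1/p})$.

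An eigenvector of $\mathsf C$ with $w_4=0$ is a multiple of $(\ii k_1,\ii k_2,\pm\sqrt\mu,0)$. Hence $w\mapsto(w_3,w_4)$ and $w\mapsto(w_1,w_4)$ are uniformly invertible on each eigenspace. The conditions at the surface are $w_4=0$ and $-F^2w_1=\eta=(w_3+f_5)/(\ii k_1)$, a small perturbation of $w_1=w_4=0$. All boundary conditions can therefore be met by adding boundary layers of norm $O(|\bm k|^{-1})$, and then $\eta=O(|\bm k|^{-1})$. Thus $\|\MM\|\lesssim|\bm k|^{-1}$ in this region, which proves (iii).

For large $|m|$ the circle $|\zeta|=\frac12|m|$ lies in this region and encloses only the poles $\omega_\pm$. Integrating $\MM$ and $\zeta\MM$ around it gives $R_++R_-=O(1)$ and $\omega_+R_++\omega_-R_-=O(|m|)$, whence (i). It follows that $\MM-\MM_\re=O(|\bm k|^{-1})$ for large $|\bm k|$ with $|\zeta|\geq\frac12|m|$. This proves (ii) outside the circle, and the maximum principle proves it inside.\qed

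For a function $G$ with $\hat G(\cdot,m)$ integrable near $t=+\infty$, define $\mathcal C_\pm G$ by
$$\widehat{\mathcal C_\pm G}(t,m)=-\ii\int_t^\infty\ee^{\ii\omega_\pm(t-t')}R_\pm\hat G(t',m)\dd t',$$
and put $\mathcal C=\mathcal C_++\mathcal C_-$. If $f\in H^1(\R^2\times(-1,0))$ satisfies \eqref{BC}, and $G=\LL f$ has this integrability for almost every $m$, then
\begin{equation}
f=\MM_\re(D)G+\mathcal CG.\label{rep}
\end{equation}
Indeed, for fixed $m\neq0$ the multiplier $\MM_\re$ is bounded, so each term $R_\pm\hat G/(\zeta-\omega_\pm)$ is square integrable in $\zeta$. Its inverse transform is therefore the solution of $(-\ii\partial_t-\omega_\pm)g=R_\pm\hat G$ which vanishes at $t=+\infty$. We call the two terms in \eqref{rep} the \emph{elliptic} and \emph{central} parts of $f$.

The central part is controlled by the flow force. For $W=(\bm V,\varrho)$ and a vector field $\bm X$ put
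$$\bm J(\bm X,W)=\tfrac12(|\bm V|^2-\varrho^2)\bm X-(\bm X\cdot\bm V)\bm V-\varrho\,\bm X\times\bm V.$$
The identity $\Grad\frac12|\bm V|^2=(\bm V\cdot\Grad)\bm V+\bm V\times\curl\bm V$ gives
\begin{equation}
|\Div\bm J(\bm X,W)|\lesssim|\Grad\bm X||W|^2+|\bm X||W||\DD W|.\label{divJ}
\end{equation}
Define a bounded quadratic form on the real functions in $L^2(\R;E_2)$ by
$$Q(w,\eta)=\int_\R\Big(\int_{-1}^02\bm J(\bm e_1,w)\cdot(1,a,0)\dd z+F^{-2}\eta^2\Big)\dd s.$$

\begin{lemma}\label{coercive}
Suppose that $f=f_++f_-$ is real and $\hat f_\pm(m)$ lies in the range of $R_\pm(m)$. Then $Q(f)\gtrsim\|f_+\|^2+\|f_-\|^2$.
\end{lemma}
\pf By Plancherel's theorem it suffices to treat the corresponding Hermitian form for fixed $m$. By \eqref{divJ} and \eqref{BC} this form is independent of $t$ along solutions of $\LL f=0$. Since $\omega_+\neq\omega_-$, the two ranges are orthogonal with respect to it. Each is spanned by a linear wave $w=(\Grad\phi,0)$, $\eta=-F^2\phi_x|_{z=0}$, where $\phi=\ee^{\ii\bm k\cdot\bm x}\cosh|\bm k|(z+1)$. The dispersion relation gives $F^{-2}|\eta|^2=\phi_z\bar\phi|_{z=0}=\int|\Grad\phi|^2\dd z$, so the form takes the value
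$$2\int_{-1}^0\big(|\phi_y|^2+|\phi_z|^2-a\Re\phi_x\bar\phi_y\big)\dd z.$$
Here $|\bm k|$ is bounded below by a constant depending only upon $F$, so $\int|\phi_z|^2\dd z\gtrsim\int|\Grad\phi|^2\dd z$ independently of $a$. The result follows if $a$ is sufficiently small.\qed

\subsection{Decay estimates}

\begin{lemma}\label{decay}
Let $S_T=\{t>T,\ -1<z<0\}$. For each $n$ and all large $T$,
$$\|U\|_{H^n(S_T)}\lesssim T^{-1},\qquad\|\nabla^2U\|_{H^n(S_T)}\lesssim T^{-3},\qquad\|U\|_{W^{n,\infty}(S_T)}\lesssim T^{-2}.$$
\end{lemma}
\pf Write $|\cdot|_T$ and $\|\cdot\|_T$ for the norms of $L^2(\{t>T\};E_2)$ and $H^n(\{t>T\};E_2)$. An estimate involving $\|\cdot\|_T$ is asserted for every $n$, with a possibly larger $n$ on its right-hand side. Equation \eqref{wz} converts vertical derivatives into horizontal ones, so it suffices to use these norms, and
$$\|\HH\|_T\lesssim\|U\|_T^2,\qquad\|\nabla\HH\|_T+\|\FF\|_T\lesssim\|U\|_T\|\nabla U\|_T.$$

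Decompose $U=U_\re+U_\rc$ according to \eqref{rep}. Using \eqref{low} near the origin and Lemma \ref{resolvent}(ii) elsewhere, we find that $\hat U_\re=\mathsf m\hat\HH$, where $\|\partial_\zeta^j\mathsf m\|\lesssim|\bm k|^{-j}$ for all $j$. The kernel of $\nabla^j\mathsf m(D)$ in the variables $(t,m)$ is therefore $O(|t|^{-1-j}\langle mt\rangle^{-1})$ for $t\neq0$. Split $\HH$ into pieces supported in $\{t<\frac34T\}$ and $\{t>\frac12T\}$ by a smooth function of $t/T$. We apply the kernel bound to the first piece, which is bounded in $L^1$, and Plancherel's theorem to the second. This gives
\begin{equation}
\|\nabla^jU_\re\|_T\lesssim T^{-1-j}+\sum_{i=0}^jT^{i-j}\|\nabla^i\HH\|_{T/2}.\label{Ue}
\end{equation}
By Lemma \ref{resolvent}(i), for some $n'$,
\begin{equation}
\|U_\rc\|_T^2\lesssim\|\FF\|_T^2+\int_T^\infty\Big(\int_t^\infty\|\FF(t')\|_{H^{n'}(\R;E_2)}\dd t'\Big)^2\dd t,\label{Uc}
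\end{equation}
and the inner integral is $O(\|U\|_t\|\nabla U\|_t)$.

The field $\bm J(\bm e_1,(\bm v,0))$ is divergence-free in the fluid, and $\bm J\cdot\bm n=F^{-2}\eta\eta_x$ at the surface by \eqref{E3}, \eqref{E4}. The flow force
$$\int_\R\Big(\int_{-1}^\eta2\bm J\cdot(1,a,0)\dd z+F^{-2}\eta^2\Big)\dd s$$
is thus constant for large $t$, and it vanishes because it is integrable in $t$. Since $U\to0$ uniformly, it follows that $Q(U(t))=o(\|U(t)\|_{L^2}^2)$. Lemma \ref{coercive} now shows that $\|U(t)\|_{L^2}\lesssim\|U_\re(t)\|_{L^2}$ for large $t$. All Sobolev norms of $U$ are finite, so \eqref{Ue} and interpolation give
$$|U|_T\lesssim T^{-1}+|U|_{T/2}^{3/2}.$$
As $|U|_T\to0$, iteration yields $|U|_T\lesssim T^{-1}$, and hence $\|U\|_T\lesssim T^{-3/4}$ by interpolation.

Estimates \eqref{Ue}, \eqref{Uc} now give $\|U\|_T\lesssim T^{-1}$ and then $\|\nabla U_\re\|_T\lesssim T^{-2}$. If $\|\nabla U\|_T\lesssim T^{-\gamma}$, then $\|U_\rc\|_T\lesssim T^{-\gamma-1/2}$ by \eqref{Uc}. Starting from $\gamma=1$ we arrive at $\|\nabla U\|_T\lesssim T^{-2}$ and $\|U_\rc\|_T\lesssim T^{-5/2}$, and \eqref{Ue} gives $\|\nabla^2U_\re\|_T\lesssim T^{-3}$. The inequality $\|f\|_\infty^2\lesssim|f|_T|\nabla^2f|_T$ for $U_\re$ and Sobolev's inequality for $U_\rc$ show that $U$ and its derivatives are $O(t^{-2})$. Hence $\|\FF\|_T\lesssim T^{-4}$, and \eqref{Uc} finally yields $\|U_\rc\|_T\lesssim T^{-3}$.\qed

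\section{Analyticity}\label{analyticity}

Let $T$ be large. Until the proof of Theorem \ref{anal} we translate $t$ so that $\{t>T\}$ becomes $\{t>0\}$.

\subsection{A holomorphic solution}

Following Hestenes \cite{Hest}, we extend functions to $t<0$ by
$$\EE G(t)=\sum_{j=1}^{N+4}c_jG(-jt),\qquad\mbox{where}\quad\sum_jc_j(-j)^l=1\quad\mbox{for $l=-1,\ldots,N+2$.}$$
The condition with $l=-1$ says that $\int_\R\EE G\dd t=0$. For $G$ with $\langle t\rangle G\in L^2$ on $\{t>0\}$ define
$$\GG G=\MM_\re(D)\EE G+\mathcal CG,\qquad t>0,$$
for each $m\neq0$ separately. This function satisfies \eqref{BC} and $\LL\GG G=G$, and it is real when $G$ is real.

\begin{lemma}\label{Gbound}
The operator $\GG$ maps $Y$ into $X$ with norm $O(\varepsilon^{-1})$.
\end{lemma}
\pf Let $(\zeta',m)\in\KK_\varepsilon$ lie in the shell $\rho'$. The Fourier transform of $\EE\ee^{\ii\zeta't}$ is $-\ii K(\zeta,\zeta')$, where
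$$K(\zeta,\zeta')=\frac1{\zeta-\zeta'}-\sum_j\frac{c_j}{\zeta+j\zeta'}.$$
The conditions on $c_j$ give
\begin{equation}
|K(\zeta,\zeta')|\lesssim\frac1{|\zeta-\zeta'|}\min\Big(\Big|\frac\zeta{\zeta'}\Big|,\Big|\frac{\zeta'}\zeta\Big|^{N+3}\Big)\label{Kest}
\end{equation}
on and above $\Gamma_0$. Furthermore $\mathcal C_\pm$ acts on $\ee^{\ii\zeta't}$ as multiplication by $R_\pm/(\zeta'-\omega_\pm)$. By Lemma \ref{resolvent}(ii) and the residue theorem, $\GG$ therefore replaces $\ee^{\ii\zeta't}$ with
$$\frac1{2\pi\ii}\int_{\Gamma_0}\ee^{\ii\zeta t}\Big(\MM_1+\frac{R_0}{\zeta-\zeta_0}\Big)K(\zeta,\zeta')\dd\zeta.$$
We represent each of the two terms by a measure in $\KK_\varepsilon$.

One of $\Gamma_1$, $\Gamma_2$ is at a distance comparable to $\rho'$ from $\zeta'$. In the first term we move $\Gamma_0$ to this contour, collecting the residue $\MM_1(\zeta',m)\ee^{\ii\zeta't}$ if $\zeta'$ is crossed. For the second term, Lemma \ref{zeros}(ii) shows that $\KK_\varepsilon$ contains a disc about $\zeta_0$ whose radius $r$ is comparable to $\varepsilon|m|$. If $|\zeta'-\zeta_0|\geq\frac12r$, we write the integral as the sum of its residues at $\zeta_0$ and $\zeta'$; note that $|\zeta'-\zeta_0|\gtrsim\varepsilon\rho'$. Otherwise we replace $\Gamma_0$ by the boundary of the disc.

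In all cases Lemma \ref{resolvent} and \eqref{Kest} show that the mass placed in the shell $\rho$ is at most a multiple of
$$\frac1{\varepsilon\rho'}\min\Big(\frac\rho{\rho'},\Big(\frac{\rho'}\rho\Big)^{N+3}\Big),$$
and $m$ is unchanged. The definition of $[\,\cdot\,]_\rho$ contributes a further factor $(\rho/\rho')^{1/2}$. Since $\varpi(\rho)\leq\varpi(\rho')\max(\rho'/\rho,(\rho/\rho')^N)$, the weighted sum over $\rho$ is $O(\varepsilon^{-1}\varpi(\rho')/\rho')$. The result follows by superposition.\qed

\begin{lemma}\label{data}
The function $U^0=U-\GG\NN(U)$ belongs to $X$, and $\|U^0\|_X\lesssim T^{-2}$ uniformly in $\varepsilon$.
\end{lemma}
\pf Let $\LL_1$ be the (constant) coefficient of $\partial_t$ in $\LL$. Then $\LL\EE U=\EE\NN(U)+H$ with
$$H=\LL_1\partial_t\Theta,\qquad\Theta(t)=1_{\{t<0\}}\sum_jc_j(1+j^{-1})U(-jt),$$
and the derivatives of $\Theta$ up to order $N+2$ vanish at $t=0$. Applying \eqref{rep} to $\EE U$ gives $U^0=\MM_\re(D)H$ for $t>0$. Since $\hat H$ is holomorphic in $\{\Im\zeta>0\}$, we find that
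$$\hat U^0(t,m)=\frac1{2\pi}\int_{\Gamma_0}\ee^{\ii\zeta t}\MM\hat H\dd\zeta=\frac1{2\pi}\int_{\Gamma_1}\ee^{\ii\zeta t}\MM_1\hat H\dd\zeta+\ii\ee^{\ii\zeta_0t}R_0\hat H(\zeta_0,m),$$
which is a representation by a measure $\nu$ in $\KK_\varepsilon$. In the shell $\rho$ we have
$$|\hat H|\lesssim\rho\,\|\hat U(\cdot,m)\|_{L^1(0,\infty)},\qquad|\hat H|\lesssim\rho^{1/2-l}\|\partial_t^l\hat U(\cdot,m)\|_{L^2(0,\infty)}\quad(l\leq N+2).$$
Lemma \ref{decay} shows that the $L^2(\mathrm dm)$-norms of the last factors are $O(T^{-1/2})$ and, for $l\geq2$, $O(T^{-3})$. Therefore
$$[\nu]_\rho\lesssim\min\big(\rho^{3/2}T^{-1/2},\ \rho^{-1}T^{-3},\ \rho^{-N-1}T^{-3}\big).$$
Using these bounds for $\rho\leq T^{-1}$, $T^{-1}<\rho\leq1$ and $\rho>1$ respectively, we obtain $\sum\varpi(\rho)[\nu]_\rho\lesssim T^{-2}$.\qed

Now choose
\begin{equation}
\varepsilon=C_1T^{-2}\label{eps}
\end{equation}
with a sufficiently large constant $C_1$. By Proposition \ref{spaces}(ii) and Lemmata \ref{Gbound}, \ref{data}, the map $f\mapsto U^0+\GG\NN(f)$ is a contraction of a ball of radius $O(T^{-2})$ in $X$ for all large $T$. Its fixed point $\tilde U$ is real and solves \eqref{BC}, \eqref{eq} for $t>0$.

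\subsection{Identification with the given flow}

\begin{lemma}\label{unique}
For all sufficiently large $T$ the functions $\tilde U$ and $U$ coincide on $\{t>0\}$.
\end{lemma}
\pf Denote differences by a dot, so that $\dot U=\tilde U-U$, and let $e$ be the norm of $\dot U$ in $H^1(\{t>0\};E_2)$. By \eqref{wz} it also bounds $\partial_z\dot w$ in $L^2$. By Proposition \ref{spaces}(i), Lemma \ref{decay} and \eqref{wz}, all derivatives of $U$ and $\tilde U$ of order at most $9$ are square integrable and
\begin{equation}
O(T^{-1}\langle t\rangle^{-1}).\label{small}
\end{equation}

We have $\dot U=\GG\dot\FF$, where $\dot\FF=\NN(\tilde U)-\NN(U)$ satisfies $\|\langle t\rangle\dot\FF\|_{L^2}\lesssim T^{-1}e$. Since $\EE\dot\FF$ has mean zero in $t$, Hardy's inequality bounds its primitive in $L^2$ by the same quantity. Lemma \ref{resolvent}(ii) thus gives
\begin{equation}
\|\MM_\re(D)\EE\dot\FF\|_{H^1}\lesssim T^{-1}e.\label{ell}
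\end{equation}
We claim that
\begin{equation}
\Big|\int_0^\infty Q(\dot U)\dd t\Big|+\Big|\int_0^\infty Q(\partial_s\dot U)\dd t\Big|\lesssim T^{-1}e^2.\label{Qest}
\end{equation}
Granting this, Lemma \ref{coercive} and \eqref{ell} show that $\mathcal C_\pm\dot\FF$ and $\partial_s\mathcal C_\pm\dot\FF$ are $O(T^{-1/2}e)$ in $L^2$. The same is then true of $\partial_t\mathcal C\dot\FF=\ii\sum_\pm\omega_\pm\mathcal C_\pm\dot\FF+\ii(R_++R_-)\dot\FF$. Hence $e\lesssim T^{-1/2}e$, and $e=0$.

It remains to prove \eqref{Qest}. The Gagliardo--Nirenberg inequality $\|f\|_{W^{3,3}}^3\lesssim\|f\|_{L^2}^2\|f\|_{W^{9,\infty}}$ on unit cubes and \eqref{small} show that
\begin{equation}
\iiint\langle t\rangle\sum_{|\alpha|\leq3}|\partial^\alpha\dot U|^3\lesssim T^{-1}e^2.\label{cubic}
\end{equation}
The same bound holds for surface integrals with $|\alpha|\leq2$. Introduce the `good unknown' $G=\dot W-(1+z)\xi\,\partial_z^\sigma W$ with $\xi=\dot\eta$, and write $G=(\bm G,G_4)$. Then $G_3=G_4=0$ at $z=-1$, and $G_4=0$ at $z=0$. Linearising about the given flow, and noting that $\partial_z^\sigma$ commutes with $\DD^\sigma$, we obtain
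\begin{equation}
\DD^\sigma G=h_0,\qquad\bm G\cdot\bm n|_{z=0}=\bm u_\rh\cdot\nabla\xi+h_1,\qquad\bm u\cdot\bm G|_{z=0}=-\mathfrak a\,\xi+h_2.\label{lin}
\end{equation}
Here $\mathfrak a=F^{-2}+\bm u\cdot\partial_z^\sigma\bm V$, and $h_0$, $h_1+\xi\,\partial_z^\sigma\bm V\cdot\bm n$ and $h_2$ are at least quadratic in $\dot U$ and its first derivatives.

Apply the divergence theorem to $t\bm J(\bm u,G)$ in the fluid over $\{t>0\}$. There is no flux through $\{t=0\}$ or the bed, and at the surface
$$\bm J\cdot\bm n=-(\bm u\cdot\bm G)(\bm G\cdot\bm n)=\tfrac12\mathfrak a\,\bm u_\rh\cdot\nabla(\xi^2)+\mathfrak a\,\xi h_1-h_2\,\bm G\cdot\bm n.$$
Integrating the first term by parts and using \eqref{divJ}, \eqref{small}, we find that
\begin{equation}
\Big|\int_0^\infty Q(G,\xi)\dd t\Big|\lesssim T^{-1}\|(G,\xi)\|_{L^2}^2+\iiint t|h_0||G|+\iint t|h_1||\xi|+\Big|\iint t\,h_2\,\bm G\cdot\bm n\Big|.\label{force}
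\end{equation}
By \eqref{small} and \eqref{cubic} the right-hand side is $O(T^{-1}e^2)$.

The pair $(\partial_sG,\partial_s\xi)$ solves a system of the same form, so \eqref{force} applies to it too. Quadratic terms are again covered by \eqref{cubic}. The linear terms in the new $h_0$ and $h_1$ are bounded by $T^{-1}\langle t\rangle^{-1}$ times $|\partial_zG|$ and $|G|+|\xi|+|\nabla\xi|$ respectively, and contribute $O(T^{-1}e^2)$. The linear term in the new $h_2$ is $-\partial_s\bm u\cdot\bm G-\xi\partial_s\mathfrak a$, and it is paired with $\partial_s\bm G\cdot\bm n$. It also contributes $O(T^{-1}e^2)$, by the duality of $H^{\pm1/2}(\R)$, because the trace of $G$ is $O(e)$ in $L^2(0,\infty;H^{1/2}(\R))$. Finally $(G,\xi)-\dot U$ is $O(T^{-1}e)$ in $H^1$, and \eqref{Qest} follows.\qed

\noindent{\bf Proof of Theorem \ref{anal}.} By Lemma \ref{unique} and Proposition \ref{spaces}(i), for each large $T$ the function $U$ is holomorphic and $O(T^{-2})$ on
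\begin{equation}
\big\{(x,y)\in\C^2\colon(M_\star-\varepsilon)^{-1}|\Im t|+2|\Im y|<\Re t-T\big\},\label{tube}
\end{equation}
where $t=x+ay$ and $\varepsilon$ is given by \eqref{eps}. Replacing $(x,v_2,v_3)$ with $(-x,-v_2,-v_3)$ produces another waveless flow, so the same holds with $t=-x+ay$. All these sets are convex and invariant under complex conjugation, so the continuations agree wherever two are defined.

Suppose that $(x,y)$ satisfies \eqref{region}. Choose the sign so that $\Re t=|\Re x|+ay$, and put $T=d/(4M_\star)$. Then
$$\Re t-\frac{|\Im t|}{M_\star-\varepsilon}\geq|\Re x|+\frac{\delta y-|\Im x|}{M_\star}-\varepsilon y\geq4T-C_1T^{-2}y\geq3T$$
if $C_0$ is sufficiently large. The set \eqref{tube} therefore contains a ball about $(x,y)$ whose radius is comparable to $d$.\qed

\section{Derivation of the reduced equation}\label{derivation}

The hydrodynamic equations persist under analytic continuation. In the region \eqref{region} Cauchy's inequalities give $\nabla^jU=O(d^{-2-j})$, and each of the following estimates may likewise be differentiated. The equations
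$$\partial_z\bm V_\rh=(1+\eta)\nabla^\sigma V_3,\qquad\partial_zV_3=-(1+\eta)\nabla^\sigma\cdot\bm V_\rh,\qquad\bm V|_{z=-1}=(\bm b,0)$$
show successively that $\partial_z\bm V$ and $V_3$ are $O(d^{-3})$, that $\bm V_\rh=\bm b+O(d^{-4})$, and that
$$V_3=-(1+z)\nabla\cdot\bm b+O(d^{-5}),\qquad\bm V_\rh=\bm b-\tfrac12(1+z)^2\nabla(\nabla\cdot\bm b)+O(d^{-6}).$$
Consequently
\begin{align*}
\eta&=-F^2\big(b_1-\tfrac12\partial_x\nabla\cdot\bm b+\tfrac12\bm b\cdot\bm b\big)+O(d^{-6}),\\
\bm q&=\eta\bm e_1+(1+\eta)\bm b-\tfrac16\nabla(\nabla\cdot\bm b)+O(d^{-6}).
\end{align*}
The equation $\nabla\cdot\bm q=0$ becomes $\nabla\cdot\Lambda\bm b=\mathcal R$, where
\begin{equation}
\mathcal R=\big(\tfrac16(\partial_x^2+\partial_y^2)-\tfrac12F^2\partial_x^2\big)\nabla\cdot\bm b+\tfrac12F^2\partial_x(\bm b\cdot\bm b)+F^2\nabla\cdot(b_1\bm b)+O(d^{-7});\label{R}
\end{equation}
in particular $\mathcal R=O(d^{-5})$. Write $\bm b=f\,(1,-\ii\delta)+g\,(1,\ii\delta)$. Since $\bm b$ is curl-free,
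\begin{equation}
(\partial_y+\ii\delta\partial_x)f=\frac{\ii}{2\delta}\mathcal R,\qquad(\partial_y-\ii\delta\partial_x)g=-\frac{\ii}{2\delta}\mathcal R.\label{transport}
\end{equation}

\begin{lemma}\label{KdVlimit}
Let $\nu\in\C$ satisfy
\begin{equation}
\nu(\nu+1)=-\frac{3(p_1-\ii\delta p_2)}{8\pi\delta},\label{nu}
\end{equation}
and put $\theta=F^4/(6\delta)$ and $\xi_0=2C_0$. The initial-value problem
\begin{equation}
u_\tau=\ii\theta(6uu_\xi-u_{\xi\xi\xi}),\qquad u(\xi,0)=\frac{\nu(\nu+1)}{(\xi-\ii\xi_0)^2}\label{KdV}
\end{equation}
has a smooth solution on $\R\times[0,1]$ with $|\partial_\xi^ju|\lesssim\langle\xi\rangle^{-2-j}$ for all $j$.
\end{lemma}
\pf For large $\ell$ the points
$$x=\ell\xi+\ii\delta\ell^3\tau,\qquad y=\ell\xi_0/\delta+\ell^3\tau,\qquad(\xi,\tau)\in\R\times[0,1],$$
satisfy \eqref{region} with $d=\ell(\xi_0+|\xi|)$. The function $u_\ell(\xi,\tau)=\frac32\ell^2f(x,y)$ therefore obeys
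$$|\partial_\xi^ju_\ell|\lesssim\langle\xi\rangle^{-2-j},\qquad\partial_\tau u_\ell=\frac{3\ii}{4\delta}\ell^5\mathcal R=O(\langle\xi\rangle^{-5}).$$
A subsequence converges locally uniformly, together with all its $\xi$-derivatives, to a function $u$ with the stated bounds. By Theorem \ref{anal} the convergence in \eqref{blowdown} is locally uniform in $\{y>0\}$. The $f$-component of $\bm b^\infty$ is $-(p_1-\ii\delta p_2)/(4\pi\delta(x-\ii\delta y)^2)$, which gives the initial value.

Fix $\tau>0$. The path $(x-\ii\delta r,y+r)$, $0\leq r\leq\ell^3\tau$, remains in the region \eqref{region}, with $d$ replaced by $d+2\delta r$. Integrating the second equation in \eqref{transport} and its derivatives along this path, we find that
$$|\nabla^jg(x,y)|\lesssim(\ell^3\tau)^{-2-j}+\ell^{-4-j}=o(\ell^{-2-j}).$$
Up to an error $o(\ell^{-5})$ we may thus replace $\bm b$ with $f\,(1,-\ii\delta)$ in \eqref{R}. By the first equation in \eqref{transport} we may also replace $\nabla$ with $(1,-\ii\delta)\partial_x$. Since $(1,-\ii\delta)\cdot(1,-\ii\delta)=F^2$, the result is
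$$\mathcal R=F^4\big(-\tfrac13f_{xxx}+3ff_x\big)+o(\ell^{-5}).$$
Equation \eqref{KdV} follows by dominated convergence in the integrated equation for $u_\ell$.\qed

\section{Solution of the reduced equation}\label{solution}

The numbers $n(n+1)$ are familiar from the rational solutions of the KdV equation (Airault, McKean \& Moser \cite{AMM}). We use the scattering theory of Gardner \emph{et al.} \cite{GGKM} to show that no other coefficient is possible in \eqref{KdV}.

\begin{lemma}\label{quant}
Suppose that $\theta,\xi_0>0$ and that \eqref{KdV} has a solution with the properties listed in Lemma \ref{KdVlimit}. Then $\nu$ is an integer.
\end{lemma}
\pf For $\kappa>0$ let $\psi$ be the solution of $-\psi_{\xi\xi}+u\psi=\kappa^2\psi$ determined by the Volterra equation
$$\psi(\xi,\tau)=\ee^{\ii\kappa\xi}+\int_\xi^\infty\frac{\sin\kappa(\xi'-\xi)}{\kappa}\,u(\xi',\tau)\psi(\xi',\tau)\dd\xi'.$$
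It satisfies $|\psi|\leq\exp(\kappa^{-1}\|u(\cdot,\tau)\|_{L^1})$. As $\xi\to-\infty$,
$$\psi=r_0\ee^{\ii\kappa\xi}+r\ee^{-\ii\kappa\xi}+o(1),\qquad r(\kappa,\tau)=\frac1{2\ii\kappa}\int_\R\ee^{\ii\kappa\xi}u\psi\dd\xi,$$
and this expansion may be differentiated in $\xi$ and $\tau$. In particular $r(\kappa,1)$ is bounded for $\kappa\geq1$.

By \eqref{KdV} the function
$$\psi_\tau-\ii\theta\big((2u+4\kappa^2)\psi_\xi-u_\xi\psi-4\ii\kappa^3\psi\big)$$
solves the same Schr\"odinger equation as $\psi$. It tends to zero as $\xi\to+\infty$, and so vanishes identically. Letting $\xi\to-\infty$ gives $r_\tau=8\theta\kappa^3r$.

At $\tau=0$ we have $\psi=\ee^{-\kappa\xi_0}\Psi(\kappa(\xi-\ii\xi_0))$, where
$$\Psi(\lambda)=\sqrt{\pi\lambda/2}\;\ee^{\ii\pi(\nu+1)/2}H^{(1)}_{\nu+1/2}(\lambda),\qquad-\pi<\arg\lambda<0.$$
The Hankel functions satisfy $H^{(1)}_\alpha(\lambda\ee^{-\ii\pi})=2\cos(\pi\alpha)H^{(1)}_\alpha(\lambda)+\ee^{-\ii\pi\alpha}H^{(2)}_\alpha(\lambda)$ (see \cite[\S10.11]{DLMF}). It follows that $\Psi(\lambda)=\ee^{\ii\lambda}+2\ii\sin(\pi\nu)\ee^{-\ii\lambda}+o(1)$ as $\Re\lambda\to-\infty$ with $\Im\lambda$ fixed. Therefore
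$$r(\kappa,1)=2\ii\sin(\pi\nu)\exp(8\theta\kappa^3-2\kappa\xi_0),$$
which is bounded only if $\sin\pi\nu=0$.\qed

Theorem \ref{main}(ii) follows from Lemmata \ref{KdVlimit} and \ref{quant} by taking real and imaginary parts in \eqref{nu}.

\section{Ships and solitary waves}

Let $F>0$ be arbitrary, and let $\Omega$ be the fluid domain of a waveless ship or of a solitary wave with localised vorticity; in the latter case put $\WW=0$. Integrals with respect to $z$ are taken over vertical sections of $\Omega$, whose length we denote by $H(\bm x)$. The fields $\bm b=\bm v_\rh|_{z=-1}$ and $\bm q=\int\bm u_\rh\dd z-\bm e_1$ are now defined on the whole plane. They are square integrable and respectively curl-free and divergence-free, so they may be used in \eqref{defp}, and $\int\bm q\cdot\bm b\dd\bm x=0$. We shall also use the fact that $\nabla\gamma_\ell$ tends to zero uniformly and weakly in $L^2(\R^2)$.

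Multiply the vertical momentum equation $\Div(v_3\bm u)+P_z+F^{-2}=0$ by $\gamma_\ell$ and integrate over $\Omega$. This gives
$$\int\gamma_\ell\,\big(P|_{z=-1}-F^{-2}H\big)\dd\bm x\to\WW.$$
The flow is irrotational near the bed, so $P|_{z=-1}=F^{-2}-b_1-\frac12|\bm b|^2$. Since
$$(\Lambda\bm b-\bm q)_1=\Big(b_1-\int v_1\dd z\Big)+(1-H-F^2b_1),$$
we conclude that
\begin{equation}
p_1=\lim_{\ell\to\infty}\int\gamma_\ell\Big(b_1-\int v_1\dd z\Big)\dd\bm x+F^2\WW+\tfrac12F^2\|\bm b\|_{L^2}^2.\label{p1}
\end{equation}

\noindent{\bf Proof of Theorem \ref{vortex}.} An integration by parts in $z$ shows that
$$b_1-\int v_1\dd z=\int z(\curl\bm u)_2\dd z-\eta(v_1+\eta_xv_3)|_{z=\eta}+\partial_x\int zv_3\dd z.$$
The limit in \eqref{p1} is therefore $I$, and $p_1=I+\frac12F^2\|\bm b\|_{L^2}^2$. By Theorem \ref{main} it remains to show that $\bm b\neq\bm0$.

If $\bm b=\bm0$, then $\bm v$ vanishes on the bed, and hence for large $|\bm x|$ by unique continuation. Suppose that $\bm v=\bm0$ for $x\leq x_0$. Then $u_1>\frac12$ for $x<x_0+\epsilon$ with some $\epsilon>0$, so every streamline in this region comes from $\{x<x_0\}$ and carries no vorticity. Thus $\bm v$ is harmonic, and therefore zero, for $x<x_0+\epsilon$. It follows that $\bm v$ and $\eta$ vanish identically, contrary to hypothesis.\qed

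\noindent{\bf Proof of Theorem \ref{ship}.} The function $\chi=\phi-\phi|_{z=-1}$ belongs to $H^1(\Omega)$, and
$$\int_\Omega\gamma_\ell\,\bm u\cdot\Grad\chi=-\int_\Omega\chi\,\bm u_\rh\cdot\nabla\gamma_\ell\to0.$$
On the other hand $\int\bm u\cdot\Grad\chi\dd z=\int(v_1+|\bm v|^2)\dd z-b_1-\bm q\cdot\bm b$. The limit in \eqref{p1} is therefore $\int_\Omega|\bm v|^2$, and
$$p_1=\int_\Omega|\bm v|^2+F^2\WW+\tfrac12F^2\|\bm b\|_{L^2}^2.$$
Since $p_1\leq0$ by Theorem \ref{main}, the hypothesis $\WW\geq0$ forces $\bm v=\bm0$. Then $\eta=0$ by \eqref{E4}, and $\bm e_1$ is tangent to $\partial\Omega$. Hence $\Omega$ is invariant under translations in $x$, and it is the undisturbed layer.\qed

\appendix
\section{Dispersion relation}\label{disprel}

Here we prove Lemma \ref{zeros}. Constants are independent of $a\in(0,1)$ until $a$ has been fixed.

The real zeros of $\Delta$ solve $F^2k_1^2=\sqrt\mu\tanh\sqrt\mu$. The right-hand side is a strictly concave function of $\mu$ whose slope at the origin is $1>F^2$. The nonzero solutions therefore form two smooth curves $k_1=\pm\kappa(k_2)$ of simple zeros, where $\kappa$ is comparable to $\langle k_2\rangle^{1/2}$ and $\kappa'$ is bounded. Part (i) follows for $a\sup|\kappa'|<1$.

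Let $(\zeta,m)$ be a zero with $\zeta\notin\R$, and put $\gamma=F^2\zeta^2$. If $\Delta_0=0$, there is a function $\varphi$ with
$$\varphi''=\mu\varphi,\qquad\varphi'(-1)=0,\qquad\varphi'(0)=\gamma\varphi(0),\qquad\int_{-1}^0|\varphi|^2\dd z=1.$$
Setting $\alpha=\int|\varphi'|^2\dd z>0$ and $\beta=|\varphi(0)|^2$, we have
\begin{equation}
\mu=\beta\gamma-\alpha.\label{A1}
\end{equation}
If instead $\mathtt s=0$, then \eqref{A1} holds with $\beta=0$ and $\alpha=-\mu>0$. Equation \eqref{A1} says that $\zeta$ is a nonreal root of the real quadratic $E\zeta^2+2am\zeta+m^2+\alpha$, where $E=1+a^2-F^2\beta$. Hence $E>0$, $E|\zeta|^2=m^2+\alpha$ and $E\Re\zeta=-am$, so that
\begin{equation}
\frac{(\Re\zeta)^2}{|\zeta|^2}=\frac{a^2}{E^2}\Big(E-\frac\alpha{|\zeta|^2}\Big).\label{A2}
\end{equation}
Moreover $|\mu|\leq(F^2\beta+E)|\zeta|^2\leq2|\zeta|^2$. Combining this with $|\varphi'(0)|^2\leq2|\mu|\sqrt\alpha$ and $\alpha\leq E|\zeta|^2$ gives
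\begin{equation}
F^4\beta|\zeta|\leq4\sqrt E.\label{A3}
\end{equation}

We claim that the quotient \eqref{A2} is strictly less than $a^2/E_0$, where $E_0=a^2+\delta^2$; equivalently, $|\Im\zeta|>M_\star|\Re\zeta|$. Since $E=E_0-F^2(\beta-1)$, this is clear if $\beta\leq1$. Suppose that $\beta>1$. It suffices to show that
\begin{equation}
(\beta-1)|\gamma|\leq\alpha,\label{A4}
\end{equation}
for then $E+\alpha/|\zeta|^2\geq E_0$ and $E^2>E^2-\alpha^2/|\zeta|^4\geq E_0(E-\alpha/|\zeta|^2)$.

First note that, by \eqref{A3},
\begin{equation}
\beta-1=\int_{-1}^0(z+1)(|\varphi|^2)'\dd z\leq2\sqrt\alpha\leq2\sqrt E\,|\zeta|\leq8F^{-4}E,\label{A5}
\end{equation}
whence $E\geq\frac19\delta^2F^2$. It follows from \eqref{A2} that $\gamma=-|\gamma|\ee^{\ii\vartheta}$ with $\vartheta=O(a)$; also $\beta\leq2F^{-2}$. Next,
$$\big(|\varphi'|^2-\Re\mu\,|\varphi|^2\big)'=2\Im\mu\,\Im(\varphi'\bar\varphi)=2(\Im\mu)^2\int_{-1}^z|\varphi|^2\leq2(\Im\mu)^2.$$
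Multiplying by $z+1$ and integrating, we obtain $\beta|\gamma|^2-(\beta-1)\Re\mu\leq\alpha+(\Im\mu)^2$. By \eqref{A1} we have $-\Re\mu\geq|\gamma|\cos\vartheta$ and $|\Im\mu|=\beta|\gamma\sin\vartheta|$, so
$$(\beta-1)|\gamma|-\alpha\leq(\beta-1)|\gamma|(1-\cos\vartheta)+|\gamma|^2(\beta^2\sin^2\vartheta-1).$$
If \eqref{A4} were false, the left-hand side would be positive, and the inequality $(\beta-1)^2\leq4\alpha$ from \eqref{A5} would give $\beta-1<4|\gamma|$. The right-hand side would then be at most $|\gamma|^2(O(a^2)-1)$, which is negative for small $a$. This proves the claim.

The claim and the inequality $(1+a^2)|\zeta|^2\geq m^2$ give $|\Im\zeta|\geq\frac34|m|$ for small $a$, which we now fix. Since $\Delta=\delta^2k_1^2+k_2^2+O(|\bm k|^4)$, Rouch\'e's theorem shows that for small $m\neq0$ there are exactly two zeros near the origin. They form a conjugate pair $\zeta_0(m)$, $\bar\zeta_0(m)$ of size $O(|m|)$. The remaining nonreal zeros are bounded away from the origin. As $|\zeta|\to\infty$ we have $\beta\to0$ by \eqref{A3}, so the upper limit of \eqref{A2} is at most $a^2/(1+a^2)<a^2/E_0$. By the claim and compactness, the supremum of \eqref{A2} over the remaining zeros is less than $a^2/E_0$. This provides $M^\star$ and completes the proof of part (ii).\qed

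\end{document}
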